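# The standard adaptive finite element method is instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop solve–estimate–mark–refine, with the residual estimator, Dörfler marking and newest vertex bisection, is instance optimal. For every right-hand side and every tolerance, the first adaptive mesh whose total error meets the tolerance has at most $C$ times as many elements as the smallest bisection mesh that meets it. This holds for every bulk parameter $\theta\in(0,1)$, in every dimension $d\ge2$ and for every polynomial degree. It covers inf-sup stable second-order problems and the Taylor–Hood discretization of the Stokes problem. No coarsening, additional mesh grading or interior nodes are needed. For symmetric diffusion problems we also prove that the unmodified maximum strategy is instance optimal, under an interior node condition.

## 1. Introduction

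The basic question about an adaptive finite element method is whether its meshes are as good as the best possible ones. There are two ways to make this precise.

*Rate optimality* says that if the best meshes with $N$ elements give errors $O(N^{-s})$, then so do the adaptive meshes.

*Instance optimality* says that every adaptive mesh $T_\ell$ competes with every mesh $S$ of comparable size:
$$
\mathcal E(T_\ell)\le C\,\mathcal E(S)\qquad\text{whenever}\qquad C(\#S-\#T_0)\le \#T_\ell-\#T_0. \tag{1.1}
$$
Here $\mathcal E$ is the total error, consisting of the error and the data oscillation, and $C$ does not depend on the right-hand side. Property (1.1) implies rate optimality for every $s$. It also covers non-algebraic rates and the whole pre-asymptotic range.

**Known results on rates.** For Dörfler marking [11] with a sufficiently small bulk parameter, rate optimality is due to Stevenson [19] and to Cascón, Kreuzer, Nochetto and Siebert [5]. An axiomatic treatment is given in [4]. Feischl proved rate optimality for Taylor–Hood elements, first with an additional grading of the meshes [12], and then without it by showing that inf-sup stability implies quasi-orthogonality [13].

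For the Poisson problem, Diening and Storn [10] recently obtained optimal rates for every $\theta<1$. This does not follow from the axioms alone [8]. Li [17] obtained optimal rates for the Poisson problem with the maximum strategy, under an interior node condition.

**Known results on instance optimality.** Binev, Dahmen and DeVore [1] obtained instance optimality by adding a coarsening step. Without coarsening, Diening, Kreuzer and Stevenson [9] proved (1.1) for the Poisson problem with linear elements. Their result was extended to Crouzeix–Raviart elements [16] and to higher degrees [14]. All three papers work in two dimensions and rely on an energy minimization structure. They use a modified maximum strategy, in which the indicators are accumulated over refinement closures.

**What is new.** Theorem 1 proves (1.1) for the standard algorithm with Dörfler marking. Theorem 2 proves it for the unmodified maximum strategy. To our knowledge, instance optimality of the plain adaptive loop was not known in any of the following cases:

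- Dörfler marking, even for the two-dimensional Poisson problem with small $\theta$;
- the unmodified maximum strategy;
- any marking strategy in dimension $d\ge3$;
- any marking strategy for nonsymmetric problems or Taylor–Hood elements.

For the problems in the last item, even rate optimality for all $\theta<1$ is new.

**Method.** The classical proof bounds the number of elements marked in one step by the size of an entire optimal mesh, and then sums a geometric series. This is why it gives only rates.

We instead charge each step to those elements that are bisected *both* in the competing mesh *and* by the algorithm itself before its error has dropped by a fixed factor. Each bisection of the competitor then receives a bounded total charge. The argument is in Section 4. It is related in spirit to the use of common coarsenings in [9] and to Zhang's analysis of orthogonal matching pursuit [23].

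To reach all $\theta<1$ we need a version of the *estimator concentration* property of Diening and Storn. They proved it for the Poisson problem through fractional Sobolev stability of the Ritz projection. Section 5 gives a different proof that also applies to nonsymmetric and saddle point problems. It uses multilevel decompositions (cf. [6]), matrix compression (cf. [7]), and polynomial approximation of inverses as in [12].

## 2. Setting and results

### 2.1 Meshes

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $T_0$ be a conforming triangulation satisfying the matching condition of [20, §4]. This can always be arranged, by a suitable labelling if $d=2$ [1] and by a preliminary subdivision in general [20].

Newest vertex bisection generates a binary forest $\mathbb K$ of closed simplices with roots $T_0$. We write $g(K)$ for the generation of $K$, $h_K=|K|^{1/d}$, and $\mathcal G_j=\{K\in\mathbb K:g(K)=j\}$. A *face* is a $(d-1)$-dimensional face.

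A *partition* $P$ is obtained from $T_0$ by finitely many bisections. Let $B(P)\subset\mathbb K$ be the set of simplices bisected along the way, so that
$$\#B(P)=\#P-\#T_0 .$$
A *mesh* is a conforming partition. We use the following facts from [1, 20].

- **(B1)** The simplices of $\mathbb K$ are uniformly shape regular, and every $\mathcal G_j$ is a mesh.
- **(B2)** For a mesh $T$ and $M\subset T$, there is a coarsest mesh $\operatorname{ref}(T,M)$ that refines $T$ and in which all elements of $M$ are bisected.
- **(B3)** If $T$ arises from $T_0$ by calls of $\operatorname{ref}$ that mark $m$ elements in total, then $\#T-\#T_0\le Cm$, with $C$ depending only on $T_0$.

Given a partition $P$, start from $T_0$ and apply $\operatorname{ref}$ to one current element belonging to $B(P)$, as long as there is one. After at most $\#B(P)$ calls this gives a mesh $\overline P$ that refines $P$. By (B2), every mesh that refines $P$ also refines $\overline P$.

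For a mesh $T$, define its *truncation* $T^j$ by
$$B(T^j)=\{K\in B(T):g(K)<j\}.$$
Both $T$ and $\mathcal G_j$ refine $\overline{T^j}$. Hence $\overline{T^j}=T^j$, so $T^j$ is a mesh.

For $K\in T$, let $\omega_T(K)$ be the set of elements of $T$ that meet $K$, and let $\omega_T^r(K)$ be the $r$-fold iterated patch. We use the same symbols for the unions of these elements. By shape regularity, the generations of touching elements of a mesh differ by at most a constant $L_0$. The hat function of a vertex $y$ is denoted by $\lambda_y$.

### 2.2 Problems and estimator

Let $X=V\times Q$ with norm $\|(v,q)\|^2=\|\nabla v\|_\Omega^2+\|q\|_\Omega^2$, where $\|\cdot\|_\omega$ is the $L^2(\omega)$ norm. Given $f\in L^2$, we seek $U=(u,\pi)\in X$ with
$$a(U,(v,q))=\int_\Omega f\cdot v\qquad\text{for all }(v,q)\in X .$$
We treat two problems.

**(E) Second-order equations.** Here $V=H^1_0(\Omega)$, $Q=\{0\}$, $p\ge1$, and
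$$a(w,v)=\int_\Omega A\nabla w\cdot\nabla v+(b\cdot\nabla w+cw)v .$$
The coefficients are constant on each element of $T_0$. The form need not be symmetric or coercive. Put $\sigma(w)=A\nabla w$ and $\mathcal Lw=-\operatorname{div}A\nabla w+b\cdot\nabla w+cw$.

**(S) The Stokes problem.** Here $V=H^1_0(\Omega)^d$, $Q=\{q\in L^2(\Omega):\int_\Omega q=0\}$, $p\ge2$, and
$$a((w,r),(v,q))=\int_\Omega\nabla w:\nabla v-r\operatorname{div}v-q\operatorname{div}w .$$
Put $\sigma(w,r)=\nabla w-rI$ and $\mathcal L(w,r)=-\Delta w+\nabla r$.

In case (E), all pressure terms and all terms involving $\operatorname{div}w$ or $\operatorname{div}u_T$ below are omitted.

Let $X_T=V_T\times Q_T\subset X$ consist of the continuous piecewise polynomials of degree $p$ and $p-1$, respectively. Our standing assumption is uniform stability:
$$
\inf_{T}\ \inf_{x\in X_T}\ \sup_{y\in X_T}\frac{a(x,y)}{\|x\|\,\|y\|}=:\beta>0 . \tag{2.1}
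$$
For (E) this holds if $a$ is coercive, or if the problem is elliptic and well posed and $T_0$ is fine enough. For (S) it holds, for example, if $d=2$ and $\#T_0\ge3$, or if $d=3$ and every element of $T_0$ has a vertex inside $\Omega$ [3].

By (2.1) and density, the continuous problem is well posed. The Galerkin projections $\Pi_T:X\to X_T$ are uniformly bounded. We write $U_T=(u_T,\pi_T)=\Pi_TU$.

Constants in $\lesssim$ and $\simeq$ depend only on $T_0$, $p$, the coefficients, $\beta$ and the parameters of the algorithm. **They never depend on $f$, on the mesh, or on the step.**

For a piecewise polynomial $W=(w,r)$ on $T$ and $K\in T$, set
$$
\begin{aligned}
\rho_T(W;K)^2&=h_K^2\|f-\mathcal LW\|_K^2+h_K\|[\sigma(W)\mathbf n]\|^2_{\partial K\cap\Omega},\\
\eta_T(W;K)^2&=\rho_T(W;K)^2+\|\operatorname{div}w\|_K^2,\\
\operatorname{osc}(K)^2&=h_K^2\min_{\varphi\in\mathbb P_p}\|f-\varphi\|_K^2 ,
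\end{aligned}
$$
where $[\cdot]$ is the jump across a face. For a set of elements we sum the squares. The usual residual indicators are $\eta_T(K)=\eta_T(U_T;K)$, and $\eta_T=\eta_T(T)$. The *total error* is defined by
$$\mathcal E(T)^2=\|U-U_T\|^2+\operatorname{osc}(T)^2 .$$

We use three standard estimates; see [22], and [5] for the last one.

- **(R1)** $\|U-U_T\|\lesssim\eta_T$.
- **(R2)** Let $W=(w,r)$ with $w\in V_T$ and $r$ any piecewise polynomial of degree $p-1$. Then
$$\rho_T(W;K)\lesssim\sup\big\{a(U-W,(v,0)): v\in V,\ \operatorname{supp}v\subset\omega_T(K),\ \|\nabla v\|_\Omega\le1\big\}+\operatorname{osc}(\omega_T(K)).$$
- **(R3)** $|\eta_T(W;M)-\eta_T(W';M)|\lesssim\|W-W'\|$ for $W,W'\in X_T$ and $M\subset T$.

In case (S), each hat function minus its mean lies in $Q_T$, and $\operatorname{div}u_T$ has mean zero. Therefore
$$
\int_\Omega\lambda_y\operatorname{div}u_T=0\qquad\text{for every vertex $y$ of $T$.} \tag{2.2}
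$$

### 2.3 The algorithm

For $k=0,1,\dots$ the algorithm performs these steps.

1. Compute $U_k=U_{T_k}$ and $\eta_k(K)=\eta_{T_k}(K)$. Stop if $\eta_k=0$.
2. Mark a nonempty set $M_k\subset T_k$.
3. Set $T_{k+1}=\operatorname{ref}(T_k,M_k)$.

Step 3 may be followed by further calls of $\operatorname{ref}$ that mark at most $C_{\rm ref}\#M_k$ elements in total. Only Theorem 2 needs this option.

Let
$$n_k(\vartheta)=\min\{\#M:\ M\subset T_k,\ \eta_k(M)^2\ge\vartheta\eta_k^2\}.$$
*Dörfler marking* with fixed $\theta,\vartheta\in(0,1)$ and $C_{\min}\ge1$ means
$$
\eta_k(M_k)^2\ge\theta\eta_k^2,\qquad \#M_k\le C_{\min}\,n_k(\vartheta). \tag{D}
$$
The usual rule is the case $\vartheta=\theta$. If the usual rule is applied to indicators that are elementwise equivalent to ours, such as those of [12], then (D) holds with a smaller $\theta$ and a larger $\vartheta<1$. Such variants are therefore included.

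The *maximum strategy* with $\theta\in(0,1]$ is
$$
M_k=\Big\{K\in T_k:\ \eta_k(K)\ge\theta\max_{K'\in T_k}\eta_k(K')\Big\}. \tag{Max}
$$
With this strategy we assume an interior node condition.

**(IN)** There is a fixed $\nu$ such that, for each $K\in M_k$, every interior face of $K$ has in its relative interior a common vertex of $T_{k+1}$ and $\mathcal G_{g(K)+\nu}$. If $p\ge2$, the same holds for $K$ and for each element of $T_k$ that shares a face with $K$.

To achieve (IN), refine the marked elements, and for $p\ge2$ their face neighbours, by a fixed number of generations. For $d=2$, two generations suffice if $p=1$, and three otherwise.

### 2.4 Main results

We allow stronger competitors than in (1.1): arbitrary partitions, conforming or not, with discontinuous best approximations. For $K\in\mathbb K$ put
$$
e(K)=\min_{v\in\mathbb P_p}\|\nabla(u-v)\|_K^2+\min_{q\in\mathbb P_{p-1}}\|\pi-q\|_K^2+\operatorname{osc}(K)^2,
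$$
and let $e(R)=\sum_{K\in R}e(K)$. Clearly $e(S)\le\mathcal E(S)^2$ for every mesh $S$.

**Theorem 1 (Dörfler marking).** *Consider (E) or (S) under assumption (2.1), and use the marking (D) with any $\theta,\vartheta\in(0,1)$. There is a constant $C$ such that the following holds for every $f\in L^2$.*

*(i) For every $\ell$ and every partition $P$ with $C(\#P-\#T_0)\le\#T_\ell-\#T_0$,*
$$\mathcal E(T_\ell)^2\le C\,e(P).$$
*In particular, (1.1) holds.*

*(ii) For every $\varepsilon>0$, the algorithm reaches a mesh with $\mathcal E(T_\ell)\le\varepsilon$. The first such mesh satisfies*
$$\#T_\ell\le C\min\{\#P: e(P)\le\varepsilon^2\}\le C\min\{\#S:\ S\text{ a mesh},\ \mathcal E(S)\le\varepsilon\}.$$

**Theorem 2 (maximum strategy).** *Consider (E) with $A$ symmetric positive definite, $b=0$ and $c=0$. Use (Max) with any $\theta\in(0,1]$, and assume (IN). Then (i) and (ii) hold.*

The value $\theta=1$ cannot be included in Theorem 1, since in general it means uniform refinement. We do not know whether Theorem 2 holds without (IN), or for the other problems of Theorem 1.

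## 3. Local errors

If $K_1,\dots,K_m$ are non-overlapping descendants of $K$, then $\sum_ie(K_i)\le e(K)$. A simplex of $\mathbb K$ that does not belong to $B(P)$ is contained in an element of $P$. Hence, for any two partitions $P$ and $P'$,
$$
e\big(P'\setminus B(P)\big)\le e(P). \tag{3.1}
$$
In particular, $e$ does not increase under refinement.

For a mesh $T$ and $K\in T$, let
$$Z_T(K)=\{z\in X:\operatorname{supp}z\subset\omega_T(K)\}.$$
The pressure component of such a $z$ has mean zero.

The $H^1$ part of the next lemma is essentially Veeser's localization theorem [21]. The pressure part uses the Stokes equations.

**Lemma 3.** *For every mesh $T$ there are $z_K\in Z_T(K)$, $K\in T$, such that*
$$U-\sum_{K\in T}z_K\in X_T,\qquad\|z_K\|^2\lesssim e(\omega_T^3(K)).$$
*Moreover,*
$$
e(T)\simeq\mathcal E(T)^2\simeq\eta_T^2 . \tag{3.2}
$$

*Proof.* We recall nodal averaging [15]. Averaging a piecewise polynomial $w$ at the Lagrange nodes gives a continuous piecewise polynomial $\bar w$ with
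$$\|w-\bar w\|_K^2+h_K^2\|\nabla(w-\bar w)\|_K^2\lesssim h_K\sum_{F\cap K\neq\emptyset}\|[w]\|_F^2 ,$$
where $F$ runs over the interior faces. If the boundary values of $\bar w$ are set to zero, the same bound holds with the boundary faces included and $[w]=w$ on them.

*The $H^1$ component.* On each $K$, let $\tilde v$ attain the first minimum in $e(K)$ and have the same mean as $u$. The Poincaré and trace inequalities give
$$h_K^{-2}\|u-\tilde v\|_K^2+h_K^{-1}\|u-\tilde v\|_{\partial K}^2\lesssim e(K).$$
Since $u$ has no jumps and vanishes on $\partial\Omega$, averaging $\tilde v$ yields $v\in V_T$ with
$$
h_K^{-2}\|u-v\|_K^2+\|\nabla(u-v)\|_K^2\lesssim e(\omega_T(K)). \tag{3.3}
$$
Assign each vertex $y$ of $T$ to one element containing it. Let the first component of $z_K$ be the sum of $\lambda_y(u-v)$ over the vertices assigned to $K$. These components sum to $u-v$, and (3.3) gives the required bound.

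*The pressure.* Let $\tilde q$ be the elementwise best approximation of $\pi$. As $v$ is continuous, $\mathbf n\cdot[\nabla v\,\mathbf n]=[\operatorname{div}v]$ on each interior face $F$. Thus
$$[\tilde q]=[\operatorname{div}v]-\mathbf n\cdot[\sigma(v,\tilde q)\mathbf n].$$
For the first term use an inverse estimate and $\operatorname{div}v=\operatorname{div}(v-u)$. For the second use (R2). Together with (3.3), this gives
$$h_K\|[\tilde q]\|_F^2\lesssim e(\omega_T^2(K))\qquad\text{for }F\subset\partial K .$$
Averaging $\tilde q$ therefore yields a continuous $q$ with $\|\pi-q\|_K^2\lesssim e(\omega^3_T(K))$.

Let the second component of $z_K$ be $(\pi-q)\mathbf 1_K-c_K\lambda_{y_K}$. Here $y_K$ is a vertex of $K$, and $c_K$ is chosen to make the mean zero. The norm of this component is $\lesssim\|\pi-q\|_K$. Subtracting all these components from $\pi$ leaves $q+\sum_Kc_K\lambda_{y_K}$. This function is continuous, piecewise of degree $p-1$, and has mean zero, so it belongs to $Q_T$.

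*The equivalences.* We have $U-U_T=(I-\Pi_T)\sum_Kz_K$. By bounded overlap of the patches, $\mathcal E(T)^2\lesssim e(T)\le\mathcal E(T)^2$. Next, (R1) and $\operatorname{osc}(T)\le\eta_T$ give $\mathcal E(T)\lesssim\eta_T$. The converse follows from (R2) and $\operatorname{div}u_T=\operatorname{div}(u_T-u)$. ∎

## 4. Proof of the main theorems

Write $E_k=e(T_k)$. This sequence is non-increasing by (3.1), and $E_k\simeq\eta_k^2$ by (3.2). We need two propositions, proved in Sections 5 and 6.

**Proposition 4 (concentration).** *There is a constant $C_0$, and for every $\delta>0$ a constant $C_\delta$, with the following property. For every mesh $T$ and every $R\subset T$ there is $R^+\subset T$ such that*
$$\#R^+\le C_\delta\,\#R,\qquad\eta_T(T\setminus R^+)^2\le\delta\,e(T)+C_0\,e(T\setminus R).$$

**Proposition 5 (summability).**

*(a) Let $(T_k)$ be any sequence of successively refined meshes with $\eta_k(T_k\setminus T_{k+1})^2\ge\theta\eta_k^2$, where $\theta\in(0,1]$. Then $E_{k+N}\le E_k/2$ for all $k$. The integer $N$ depends only on $\theta$ and the fixed data.*

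*(b) Under the assumptions of Theorem 1 or Theorem 2,*
$$
\sum_{j\ge k}\eta_j(M_j)^2\lesssim E_k\qquad\text{for all }k. \tag{4.1}
$$

*Proof of Theorems 1 and 2.* For each step with $E_k>0$, put $w_k=\eta_k(M_k)^2/E_k$.

**Step 1: a property of both markings.** We claim that
$$
\#M_k\lesssim w_k\,n_k(\vartheta). \tag{4.2}
$$
For (D) this holds because $w_k\gtrsim\theta$. For (Max), take $\vartheta=1/2$ and let $t=\max_K\eta_k(K)^2$. Then $\theta^2t\,\#M_k\le\eta_k(M_k)^2$ and $\eta_k^2/2\le t\,n_k(1/2)$, which gives (4.2).

Choose $\delta>0$ and $\kappa\in(0,1)$ so small that $(\delta+2C_0\kappa)\,e(T)\le(1-\vartheta)\eta_T^2$ for all meshes. This is possible by (3.2). If $e(T_k\setminus R)\le2\kappa E_k$, then the set $R^+$ of Proposition 4 satisfies $\eta_k(R^+)^2\ge\vartheta\eta_k^2$. Thus $n_k(\vartheta)\le C_\delta\#R$, and we obtain
$$
R\subset T_k,\quad e(T_k\setminus R)\le2\kappa E_k\qquad\Longrightarrow\qquad\#M_k\lesssim w_k\,\#R. \tag{4.3}
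$$

**Step 2: convergence.** Suppose that $E_\infty:=\inf_kE_k>0$, so that the algorithm does not stop. By density there is $j$ with $e(\mathcal G_j)\le\kappa E_\infty$. By (3.1), we can apply (4.3) with $R=T_k\cap B(\mathcal G_j)$. This gives
$$1\le\#M_k\lesssim w_k\,\#B(\mathcal G_j)\qquad\text{for all }k.$$
But $\sum_kw_k<\infty$ by (4.1), a contradiction. Hence $\inf_kE_k=0$.

**Step 3: the charging argument.** We show that for every partition $P$,
$$
E_\ell>0,\quad e(P)\le\kappa E_\ell\qquad\Longrightarrow\qquad\sum_{k=0}^{\ell}\#M_k\lesssim\#P-\#T_0 . \tag{4.4}
$$
For $k\le\ell$, let $k^+$ be the first index with $E_{k^+}\le\kappa E_k$. It exists by Step 2. Define
$$R_k=T_k\cap B(P)\cap B(T_{k^+}).$$
Applying (3.1) twice,
$$e(T_k\setminus R_k)\le e\big(T_k\setminus B(P)\big)+e\big(T_k\setminus B(T_{k^+})\big)\le e(P)+E_{k^+}\le2\kappa E_k .$$
So (4.3) applies to $R_k$. Exchanging the order of summation gives
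$$
\sum_{k=0}^\ell\#M_k\lesssim\sum_{k=0}^\ell w_k\,\#R_k=\sum_{K\in B(P)}\ \sum_{k\in I_K}w_k,\qquad I_K=\{k\le\ell:K\in R_k\}.
$$

Fix $K$ with $I_K\ne\emptyset$, and let $i=\min I_K$. Then $K$ has already been bisected in $T_{i^+}$. For every $k\in I_K$, however, $K$ is still an element of $T_k$. Hence $k<i^+$, which means $E_k>\kappa E_i$. By (4.1),
$$\sum_{k\in I_K}w_k\le\frac1{\kappa E_i}\sum_{k\ge i}\eta_k(M_k)^2\lesssim1 .$$
Summing over $K\in B(P)$ proves (4.4). Combining it with (B3), we find a constant $C_1$ such that
$$
E_\ell>0,\quad e(P)\le\kappa E_\ell\qquad\Longrightarrow\qquad\#T_{\ell+1}-\#T_0\le C_1(\#P-\#T_0). \tag{4.5}
$$

**Step 4: proof of (i).** We may assume $E_\ell>0$. Suppose that $C_1(\#P-\#T_0)\le\#T_\ell-\#T_0$. Since $\#T_{\ell+1}>\#T_\ell$, the conclusion of (4.5) fails. Therefore $e(P)>\kappa E_\ell\gtrsim\mathcal E(T_\ell)^2$.

**Step 5: proof of (ii).** The tolerance is reached by Step 2. Let $\ell$ be the first index at which this happens. The case $\ell=0$ is trivial, so let $\ell\ge1$ and $e(P)\le\varepsilon^2$. Then $e(P)<\mathcal E(T_{\ell-1})^2\lesssim E_{\ell-1}$.

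Put $S_0=\overline P$ and $S_{i+1}=\operatorname{ref}(S_i,S_i)$. Proposition 5(a) with $\theta=1$ gives an index $i\lesssim1$ with $e(S_i)\le\kappa E_{\ell-1}$. By (B3) and induction, $\#S_i\lesssim\#P$. Now (4.5), applied to $S_i$ at step $\ell-1$, gives $\#T_\ell\lesssim\#S_i\lesssim\#P$. ∎

## 5. Proof of Proposition 4

We show that the map from the local pieces $z_K$ of Lemma 3 to the local residuals is close in norm to a sparse block matrix, uniformly in the mesh.

### 5.1 Interaction between generations

Extend all functions by zero outside $\Omega$, and put $s_j=2^{-j/d}$. For $K\in\mathbb K$, let $O_K$ be the closed ball of radius $\Lambda s_{g(K)}$ around the barycentre of $K$. Fix $\Lambda$ so large that the concentric ball of half the radius contains $\omega_T^2(K)$ for every mesh $T\ni K$, and contains $\Omega$ if $K\in T_0$. The balls of any one generation have bounded overlap.

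With $L=2L_0+1$, define
$$Z_K=\{z\in X:\operatorname{supp}z\subset O_K\},\qquad Y_K=Z_K\cap X_{\mathcal G_{g(K)+L}} .$$

For a polynomial $G$ of degree at most $p$ on $K$, and $0<t\lesssim h_K$, inverse estimates give
$$
\|G\|^2_{\{x\in K:\ \operatorname{dist}(x,\partial K)\le t\}}+t^2|K|\,\|\nabla G\|^2_{L^\infty(K)}\lesssim\frac t{h_K}\|G\|_K^2 . \tag{5.1}
$$

**Lemma 6.** *Let $\alpha$ be the form $a$, its transpose, or the inner product of $X$. Let $y=\sum_{K\in\mathcal G_i}y_K$ with $y_K\in Y_K$, and $z=\sum_{K\in\mathcal G_j}z_K$ with $z_K\in Z_K$. Then*
$$|\alpha(y,z)|\lesssim\min\{1,2^{-(j-i)/(2d)}\}\Big(\sum_K\|y_K\|^2\Big)^{1/2}\Big(\sum_K\|z_K\|^2\Big)^{1/2}.$$

*Proof.* By bounded overlap, $\|y\|^2\lesssim\sum\|y_K\|^2$ and $\|z\|^2\lesssim\sum\|z_K\|^2$. This settles the case $j\le i$.

Let $j>i$. We can write
$$\alpha(y,(v,q))=\int G\cdot(\nabla v,q)+G_0\cdot v ,$$
where $G$ and $G_0$ are piecewise polynomials on $\mathcal G_{i+L}$ with $L^2$ norms $\lesssim\|y\|$. For $z_K=(v,q)$, both $\nabla v$ and $q$ have mean zero on $O_K$, and $\|v\|_{O_K}\lesssim s_j\|\nabla v\|_{O_K}$. Hence
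$$|\alpha(y,z_K)|\lesssim\Big(\min_{\mathbf c\ \mathrm{constant}}\|G-\mathbf c\|_{O_K}+s_j\|G_0\|_{O_K}\Big)\|z_K\| .$$

We apply (5.1) on the elements of $\mathcal G_{i+L}$ with $t=2\Lambda s_j$. The balls contained in a single element are controlled by the gradient term. For the other balls take $\mathbf c=0$; they meet each element only within distance $t$ of its boundary. Thus
$$\sum_{K\in\mathcal G_j}\min_{\mathbf c}\|G-\mathbf c\|_{O_K}^2\lesssim\frac{s_j}{s_i}\|G\|_\Omega^2 .$$
The Cauchy–Schwarz inequality and $s_j\le(s_j/s_i)^{1/2}$ complete the proof. ∎

### 5.2 A stable decomposition of $X_T$

Fix a mesh $T$ and form the Hilbert direct sums
$$\mathbf Y=\bigoplus_{K\in T\cup B(T)}(Y_K\cap X_T),\qquad\mathbf Z=\bigoplus_{K\in T}Z_T(K).$$
Let $\Psi:\mathbf Y\to X$ and $\Phi:\mathbf Z\to X$ be the maps that add up the components. Then $\|\Phi\|\lesssim1$ by bounded overlap. Also $\|\Psi\|\lesssim1$, by Lemma 6 for the inner product and Young's inequality for sequences.

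**Lemma 7.** *Every $x\in X_T$ can be written as $x=\Psi\mathbf y$ with $\|\mathbf y\|\lesssim\|x\|$.*

*Proof.* Let $x=(v,q)$ and $B_j=B(T)\cap\mathcal G_j=T^j\setminus T$. The mesh $T^{j+1}$ arises from $T^j$ by bisecting each element of $B_j$ once. We have $T^0=T_0$, and $T^j=T$ for large $j$.

*The $H^1$ component.* Define $J_j:L^2\to V_{T^j}$ as follows. For each Lagrange node inside $\Omega$, choose an element of $T^j$ containing it. Project in $L^2$ onto $\mathbb P_p$ on that element, and evaluate at the node. Boundary values are zero. Then $\|J_jw\|_K\lesssim\|w\|_{\omega_{T^j}(K)}$ for $K\in T^j$.

If $K\in T^j$ meets no element of $B_j$, then $v$ is a polynomial on each element of $\omega_{T^j}(K)$, and so $J_jv=v$ on $K$. If $K$ meets some $K'\in B_j$, we claim that
$$
\|v-J_jv\|_K\lesssim\|v-\varphi\|_{O_{K'}}\qquad\text{for all affine }\varphi. \tag{5.2}
$$
If $K\cap\partial\Omega=\emptyset$, this holds because $J_j\varphi=\varphi$ on $K$. Otherwise $O_{K'}\setminus\Omega$ contains a ball of radius $\simeq s_j$, since $\Omega$ is Lipschitz. As $v=0$ on that ball, $\|\varphi\|_{O_{K'}}\lesssim\|v-\varphi\|_{O_{K'}}$. Hence $\|v\|_{O_{K'}}\lesssim\|v-\varphi\|_{O_{K'}}$, and (5.2) follows again.

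Split $v\in H^1(\mathbb R^d)$ at the frequency $|\xi|=1/s_j$, and apply the Bramble–Hilbert lemma to the low-frequency part. With (5.2) this gives
$$\|v-J_jv\|_\Omega^2\lesssim\sum_{K'\in\mathcal G_j}\min_{\varphi}\|v-\varphi\|^2_{O_{K'}}\lesssim\int_{\mathbb R^d}\min\{1,s_j^4|\xi|^4\}\,|\hat v(\xi)|^2\,d\xi .$$
We have $\sum_js_j^{-2}\min\{1,s_j^4|\xi|^4\}\lesssim|\xi|^2$. So the functions $v_j=(J_{j+1}-J_j)v\in V_{T^{j+1}}$ satisfy
$$
v=J_0v+\sum_jv_j,\qquad\sum_js_j^{-2}\|v_j\|_\Omega^2\lesssim\|\nabla v\|_\Omega^2 . \tag{5.3}
$$

The function $v_j$ vanishes on every element of $T^j$ that meets no element of $B_j$. Expand it in the nodal basis of $V_{T^{j+1}}$. Each nonzero term is supported in $\omega^2_{T^j}(K')$ for some $K'\in B_j$, and hence lies in $Y_{K'}\cap X_T$. Assign the term to this $K'$. By inverse estimates and $L^2$ stability of the nodal basis, the squared norms of the resulting components sum to $\lesssim s_j^{-2}\|v_j\|_\Omega^2$.

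Finally, assign $J_0v$ to one root. With (5.3), this gives the required decomposition of $(v,0)$.

*The pressure.* Write $(\cdot,\cdot)$ for the $L^2$ product. Define
$$\mathcal C_jq=\sum_y\frac{(q,\lambda_y)}{(1,\lambda_y)}\lambda_y ,$$
where the $\lambda_y$ are all the hat functions of $T^j$, including those at boundary vertices. Define $\mathcal C_T$ in the same way on $T$. These operators are symmetric, satisfy $0\le\mathcal C_j\le I$, and preserve constants and integrals. We decompose
$$q=\mathcal C_0q+\sum_j(\mathcal C_{j+1}-\mathcal C_j)q+(q-\mathcal C_Tq),$$
and assign $\mathcal C_0q$ to a root.

For the last term, expand $q=\sum_iq_i\phi_i$ in the nodal basis of the continuous piecewise polynomials of degree $p-1$ on $T$. Each function $q_i(\phi_i-\mathcal C_T\phi_i)$ has mean zero. It is supported in $\omega^2_T(K)$, where $K\in T$ contains the node of $\phi_i$. So it belongs to $Y_K\cap X_T$. The squared norms of these functions sum to $\lesssim\|q\|_\Omega^2$.

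For the middle terms, let $\lambda_y$ and $\lambda'_z$ be the hat functions of $T^j$ and $T^{j+1}$, and set
$$D_{j,y}q=\sum_z\lambda_y(z)\frac{(q,\lambda_z')}{(1,\lambda_z')}\lambda_z'-\frac{(q,\lambda_y)}{(1,\lambda_y)}\lambda_y .$$
Since $\sum_y\lambda_y(z)=1$, we have $\sum_yD_{j,y}=\mathcal C_{j+1}-\mathcal C_j$. Each $D_{j,y}$ is symmetric and has norm at most one, being the difference of two operators between $0$ and $I$. It annihilates constants, because $\lambda_y=\sum_z\lambda_y(z)\lambda'_z$. Its range therefore consists of mean-zero functions supported in $\operatorname{supp}\lambda_y$.

Moreover, $D_{j,y}=0$ unless $y$ is a vertex of some $K\in B_j$. In that case its range lies in the pressure part of $Y_K\cap X_T$, and we assign $D_{j,y}q$ to $K$. By symmetry, $\|D_{j,y}q\|_\Omega$ is at most the norm of the orthogonal projection of $(0,q)$ onto $Y_K\cap X_T$. That projection is the $K$-component of $\Psi^*(0,q)$. Each $K$ is used at most $d+1$ times, so
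$$\sum_{j,y}\|D_{j,y}q\|_\Omega^2\lesssim\|\Psi^*(0,q)\|^2\lesssim\|q\|_\Omega^2 .$$
This gives the required decomposition of $(0,q)$. ∎

### 5.3 Sparse approximation of the Galerkin error operator

Operators between the spaces $\mathbf Y$ and $\mathbf Z$ are block matrices indexed by simplices. Call such an operator *$N$-sparse* if every block row and every block column contains at most $N$ nonzero blocks.

Call a family of such operators, indexed by the meshes $T$, *almost sparse* if:

- it is uniformly bounded, and
- for every $\tau>0$ there is $N$, independent of $T$, such that each member is within $\tau$ in norm of an $N$-sparse operator.

Linear combinations, products and adjoints of almost sparse families are almost sparse. So are norm limits that are uniform in $T$.

Define $\mathcal A:X\to X$ by $\langle\mathcal Ax,y\rangle=a(x,y)$.

**Lemma 8.** *The family $\Gamma=\Phi^*\mathcal A(I-\Pi_T)\Phi:\mathbf Z\to\mathbf Z$ is almost sparse.*

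*Proof.* The operator $\Phi^*\mathcal A\Phi$ is $N$-sparse for a fixed $N$, because $a$ is local.

Next consider $H=\Psi^*\mathcal A\Psi$. Its $(K,K')$ block vanishes unless $O_K$ meets $O_{K'}$. Delete all blocks with $|g(K)-g(K')|>r$. What remains is $N(r)$-sparse. By Lemma 6 and Young's inequality, the deleted part has norm $\lesssim2^{-r/(2d)}$. Thus $H$ is almost sparse.

For $\Phi^*\mathcal A\Psi$ and $\Psi^*\mathcal A\Phi$ we need one more observation. Suppose that $y\in Y_{K'}\cap X_T$ has a nonzero interaction with $z\in Z_T(K)\subset Z_K$. Then $y$ is a nonzero polynomial on some element of $\omega_T(K)$. That element is therefore contained in $O_{K'}$, so $g(K')\le g(K)+L_1$ for a fixed $L_1$. Consequently, for $r>L_1$, every nonzero deleted block has $g(K)>g(K')+r$. This is the case in which Lemma 6 gives decay. Hence both operators are almost sparse.

It remains to express $\Pi_T$ through these operators. Let $\mathbf Y_0=(\ker\Psi)^\perp=\operatorname{ran}\Psi^*$. Both $H$ and $H^*$ map into $\mathbf Y_0$. By Lemma 7, $\Psi:\mathbf Y_0\to X_T$ is an isomorphism, and it and its inverse are uniformly bounded. Then (2.1) gives $\|H\mathbf y\|\simeq\|\mathbf y\|$ on $\mathbf Y_0$. So the spectrum of $H^*H|_{\mathbf Y_0}$ lies in a compact interval $\mathcal I\subset(0,\infty)$ that is independent of $T$.

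The Galerkin equations say that $\Pi_Tx=\Psi\mathbf y$, where $\mathbf y\in\mathbf Y_0$ solves $H\mathbf y=\Psi^*\mathcal Ax$. Therefore
$$\Gamma=\Phi^*\mathcal A\Phi-(\Phi^*\mathcal A\Psi)\,\big(H^*H|_{\mathbf Y_0}\big)^{-1}H^*\,(\Psi^*\mathcal A\Phi).$$
Choose polynomials $\chi_m(t)$ that converge to $1/t$ uniformly on $\mathcal I$. Replacing the inverse by $\chi_m(H^*H)$ gives almost sparse families that converge to $\Gamma$ uniformly in $T$. ∎

*Proof of Proposition 4.* Let $\mathbf z=(z_K)$ be given by Lemma 3. Then $\|\mathbf z\|^2\lesssim e(T)$ and $U-U_T=(I-\Pi_T)\Phi\mathbf z$. Hence
$$\|(\Gamma\mathbf z)_K\|=\sup\{a(U-U_T,\phi):\phi\in Z_T(K),\ \|\phi\|\le1\}.$$
We claim that
$$
\eta_T(K)^2\lesssim\|(\Gamma\mathbf z)_K\|^2+e(\omega_T(K)). \tag{5.4}
$$
For the part $\rho_T$ this is (R2). For the divergence term, take $\phi=(0,\mathbf 1_K\operatorname{div}u_T-c_K\lambda_y)$, where $y$ is a vertex of $K$ and $c_K$ makes the mean zero. Then $\|\phi\|\lesssim\|\operatorname{div}u_T\|_K$, and (2.2) gives $a(U-U_T,\phi)=\|\operatorname{div}u_T\|_K^2$. This proves (5.4).

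Let $R'=\bigcup_{K\in R}\omega_T^3(K)$. Split $\mathbf z=\mathbf z'+\mathbf z''$, where $\mathbf z'$ contains the components indexed by $R'$. By Lemma 3,
$$\|\mathbf z''\|^2\lesssim e(T\setminus R).$$

For $\tau>0$, Lemma 8 provides an $N$-sparse operator $\Gamma_\tau$ with $\|\Gamma-\Gamma_\tau\|\le\tau$. Let $R^+$ consist of $R'$ and all $K$ with $(\Gamma_\tau\mathbf z')_K\ne0$. Then $\#R^+\lesssim(N+1)\#R$.

Outside $R^+$, the vector $\Gamma\mathbf z$ agrees with $(\Gamma-\Gamma_\tau)\mathbf z'+\Gamma\mathbf z''$. Summing (5.4) over $T\setminus R^+$ therefore gives
$$\eta_T(T\setminus R^+)^2\lesssim\tau^2e(T)+e(T\setminus R),$$
with a constant independent of $\tau$. Choosing $\tau$ small in terms of $\delta$ completes the proof. ∎

## 6. Proof of Proposition 5

### 6.1 Dörfler marking

Linear convergence under Dörfler marking is essentially known [13]. We give a proof because the term $\|\operatorname{div}u_T\|_K$ carries no mesh-size factor, so the usual estimator reduction does not apply to it.

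We use Feischl's quasi-orthogonality theorem [13]. It states that for nested Galerkin spaces satisfying (2.1), there are $C,\gamma>0$, depending only on $\beta$ and the norm of $a$, such that
$$
\sum_{j=k}^{k+N-1}\|U_{j+1}-U_j\|^2\le CN^{1-\gamma}\|U-U_k\|^2\qquad\text{for all }k\ge0,\ N\ge1. \tag{6.1}
$$

**Lemma 9.** *In case (S), let the mesh $T'$ refine $T$. Let $\Omega_r$ be the union of the elements of $T'$ that lie at least $r$ generations below their ancestor in $T$. Then*
$$\|\operatorname{div}u_T\|^2_{\Omega_r}\lesssim\|U_{T'}-U_T\|^2+2^{-r/d}\|\operatorname{div}u_T\|_\Omega^2 .$$

*Proof.* Put $w=\operatorname{div}u_T$. Let $y$ run over the vertices of the elements forming $\Omega_r$, let $\lambda_y$ be their hat functions on $T'$, and set $w_y=(w,\lambda_y)/(1,\lambda_y)$. Then
$$\|w\|_{\Omega_r}^2\le\sum_y\int\lambda_yw^2=\sum_yw_y^2\int\lambda_y+\sum_y\min_{c\in\mathbb R}\int\lambda_y(w-c)^2 .$$
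By (2.2) on $T'$, the number $w_y$ is also the weighted mean of $w-\operatorname{div}u_{T'}$. Jensen's inequality bounds the first sum by $\|w-\operatorname{div}u_{T'}\|_\Omega^2$.

For the second sum, note that every $K\in T$ overlapping $\operatorname{supp}\lambda_y$ contains $y$. Thus this support has diameter at most $t\simeq2^{-r/d}h_K$. If the support lies in a single $K$, take $c=w(y)$. Otherwise $y\in\partial K$ for each such $K$, and we take $c=0$. By (5.1), the second sum is $\lesssim2^{-r/d}\|w\|_\Omega^2$. ∎

*Proof of Proposition 5(a).* Let $r,m,N$ be positive integers with $m$ dividing $N$. Suppose that $E_{k+N}>E_k/2$, and write $E=E_k$. Then $\eta_j^2\simeq E$ for $k\le j\le k+N$.

Divide these $N$ steps into blocks of length $m$. By (6.1) and the Cauchy–Schwarz inequality, there is a block, starting at some index $i$, on which
$$\|U_j-U_i\|^2\lesssim m^2N^{-\gamma}E\qquad(i\le j\le i+m).$$
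Let $F_j=T_j\setminus T_{j+1}$. All sums below run over $i\le j<i+m$. The hypothesis and (R3) give
$$
m\theta E\lesssim\sum_j\eta_j(F_j)^2\lesssim\sum_j\eta_{T_j}(U_i;F_j)^2+m^3N^{-\gamma}E. \tag{6.2}
$$

The flux of the fixed function $U_i$ has no jumps inside elements of $T_i$. Bisection reduces $h_K$ by the factor $2^{-1/d}$. Hence
$$(1-2^{-1/d})\,\rho_{T_j}(U_i;F_j)^2\le\rho_{T_j}(U_i;T_j)^2-\rho_{T_{j+1}}(U_i;T_{j+1})^2 .$$
Telescoping gives $\sum_j\rho_{T_j}(U_i;F_j)^2\lesssim E$.

In case (S), apply Lemma 9 with $T=T_i$ and $T'=T_{i+m}$. Almost every point outside $\Omega_r$ lies in an element of $F_j$ for fewer than $r$ indices $j$. Therefore
$$\sum_j\sum_{K\in F_j}\|\operatorname{div}u_i\|_K^2\le r\|\operatorname{div}u_i\|_\Omega^2+m\|\operatorname{div}u_i\|_{\Omega_r}^2\lesssim\big(r+m2^{-r/d}+m^3N^{-\gamma}\big)E .$$

Insert these bounds into (6.2) and divide by $mE$:
$$\theta\lesssim2^{-r/d}+\frac{1+r}m+m^2N^{-\gamma}.$$
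The hidden constant is independent of $r$, $m$ and $N$. Choosing first $r$, then $m$, and then $N$ large enough gives a contradiction. ∎

For Dörfler marking, part (b) follows at once:
$$\sum_{j\ge k}\eta_j(M_j)^2\lesssim\sum_{j\ge k}E_j\le2NE_k .$$

### 6.2 The maximum strategy

Here (4.1) follows from the discrete lower bound of Morin, Nochetto and Siebert [18], as in [17]. We include the argument. Let $f_K$ be the $L^2(K)$ projection of $f$ onto $\mathbb P_{p-2}$, with $\mathbb P_{-1}=\{0\}$. Put
$$\zeta(K)=h_K^2\|f-f_K\|_K^2,\qquad w=u_{k+1}-u_k .$$

Fix $K\in M_k$, and let $y$ be one of the vertices provided by (IN). Then $y$ is a vertex of the truncation of $T_{k+1}$ at generation $g(K)+\nu+L_0$. Let $\lambda$ be its hat function on that mesh. It has three properties.

- Its support lies in the one or two elements of $T_k$ that contain $y$.
- We have $\lambda\varphi\in V_{T_{k+1}}$ for every $\varphi\in\mathbb P_{p-1}$.
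- We have $\lambda(y)=1$ and $|\nabla\lambda|\lesssim h_K^{-1}$. Hence $\int\lambda\varphi^2\simeq\int\varphi^2$ for $\varphi\in\mathbb P_{p-1}$, where both integrals are over the element or face that has $y$ in its relative interior.

We test the identity $a(w,\phi)=\int f\phi-a(u_k,\phi)$, valid for $\phi\in V_{T_{k+1}}$, with functions $\phi=\lambda\varphi$.

First let $K'$ be $K$ or one of its face neighbours. For $p\ge2$, take $\varphi=f_{K'}-\mathcal Lu_k$ and integrate by parts. This gives
$$h_{K'}^2\|f-\mathcal Lu_k\|_{K'}^2\lesssim\|\nabla w\|_{K'}^2+\zeta(K').$$
For $p=1$ this bound is trivial.

Next let $F=K\cap K'$ be an interior face. Take for $\varphi$ the jump $[\sigma(u_k)\mathbf n]$, extended constantly in the normal direction. This gives
$$h_K\|[\sigma(u_k)\mathbf n]\|_F^2\lesssim\|\nabla w\|_{K\cup K'}^2+h_K^2\|f-\mathcal Lu_k\|^2_{K\cup K'} .$$

By (IN), all the elements $K'$ involved are bisected. Bisection reduces $\zeta$ by at least the factor $2^{-2/d}$. Summing over $K\in M_k$, we obtain
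$$\eta_k(M_k)^2\lesssim a(u_{k+1}-u_k,u_{k+1}-u_k)+\zeta(T_k)-\zeta(T_{k+1}).$$
Since $a$ is symmetric and positive definite, the right-hand side telescopes by the Pythagorean identity. Also $\zeta(T_k)\le\eta_k^2$, because $\mathcal Lu_k$ has degree at most $p-2$ on each element. Therefore
$$\sum_{j\ge k}\eta_j(M_j)^2\lesssim a(u-u_k,u-u_k)+\zeta(T_k)\lesssim E_k .$$
This completes the proof of Proposition 5, and with it the proofs of Theorems 1 and 2. ∎
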